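\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{section}

\newcommand\NN{\mathbb{N}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\RR{\mathbb{R}}
\newcommand\FF{\mathbb{F}}
\newcommand\EE{\mathbb{E}}
\newcommand\cT{\mathcal{T}}
\newcommand\tK{\widetilde K}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\Leb{Leb}
\DeclareMathOperator\mass{mass}
\DeclareMathOperator\imp{imp}

\begin{document}

\title[Postage stamp asymptotics in every order]
      {Postage stamp asymptotics in every order via rounding of measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

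\begin{abstract}
Let $n(h,k)$ be the largest $n$ such that $k$ well chosen denominations
pay every postage up to~$n$ with at most $h$ stamps.  For every
fixed~$h$, the ratio of $n(h,k)$ to the counting bound $\binom{h+k}{h}$
converges as $k \to \infty$.  The limit~$c_h$ is the largest fraction of
the uniform distribution on $[0,1]$ that fits under the $h$th
convolution power of a probability measure on $[0,\infty)$.  It strictly
exceeds $\Gamma(1+1/h)^h$, and as $h \to \infty$ it tends to an extremal
constant $c_\infty > 0.617$ for infinitely divisible laws.  For fixed~$k$
instead, the leading coefficient of $n(h,k)$ is an algebraic number.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

\subsection*{Overview}

The number of available sums limits how much an additive basis can
cover.  The postage stamp problem, which goes back to Rohrbach
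\cite{Roh37}, asks how much of that limit can be reached on an interval.
It concerns the largest integer $n(h,k)$ for which some set $A$ of $k$
positive integers satisfies
$$
  \{0, 1, \dots, n(h,k)\} \subseteq h\bigl(A \cup \{0\}\bigr),
$$
where $hB$ is the set of sums of $h$ elements of~$B$, repetition
allowed.  See \cite{Nat26} for a recent list of questions.

\begin{example}\label{e:known}
The classical estimates are as follows.
\begin{enumerate}
\item
Positional notation and counting give
$(\lfloor k/h \rfloor + 1)^h \leq n(h,k) + 1 \leq \binom{h+k}{h}$.  For
large~$k$ these bounds differ by a factor of about $h^h/h!$.
\item
Rohrbach's conjecture $n(2,k) \sim k^2/4$ was refuted by H\"ammerer and
Hofmeister \cite{HH76}.  Kohonen \cite{Koh17} and Yu \cite{Yu15} proved
$$
  0.2891 < \liminf_{k\to\infty} \frac{n(2,k)}{k^2}
  \leq \limsup_{k\to\infty} \frac{n(2,k)}{k^2} \leq 0.4585.
$$
\item
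For $h \geq 3$, the constructions of Mrose \cite{Mro79} and the upper
bounds of Yu \cite{Yu15} likewise leave a gap.
\item
When $k$ is fixed and $h \to \infty$, one has $n(h,2) \sim h^2/4$
\cite{Sto55} and $n(h,3) \sim 4h^3/81$ \cite{Hof68}.  Kirfel
\cite{Kir90} proved that $n(h,k)/h^k$ converges for every~$k$.
\end{enumerate}
\end{example}

These estimates leave open whether $n(h,k)/k^h$ converges for every
fixed~$h$, and if so to what.  The main result answers both questions
(Theorem~\ref{t:main}).  Write $\Leb$ for Lebesgue measure on $[0,1]$.

\begin{theorem}\label{t:A}
For every $h \geq 2$,
$$
  \lim_{k \to \infty} \frac{n(h,k)}{k^h/h!} = c_h,
$$
where $c_h$ is the supremum of the numbers $c$ such that
$\mu^{*h} \geq c\Leb$ for some probability measure $\mu$ on $[0,\infty)$.
\end{theorem}

Thus the only asymptotic obstruction to an efficient basis is its
large-scale distribution.  Integrality costs nothing, so lower bounds for
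$n(h,k)$ can be proved by writing down measures
(Theorems~\ref{t:strict} and~\ref{t:large}).

\begin{theorem}\label{t:B}
The constants $c_h$ have the following properties.
\begin{enumerate}
\item
$c_h > \Gamma(1 + 1/h)^h$ for every $h \geq 2$.  In particular
$\lim n(2,k)/k^2 > \pi/8$.
\item
$\lim_{h \to \infty} c_h = \inf_h c_h = c_\infty$, the supremum of the
numbers $c$ such that some infinitely divisible law on $[0,\infty)$
dominates $c\Leb$.
\item
$c_\infty \geq \frac{11}{10}e^{-\gamma} > 0.617$, where $\gamma$ is
Euler's constant.
\end{enumerate}
\end{theorem}

Hence in every order, an optimal basis with many denominations reaches
more than $61\%$ of the counting bound.

The closest earlier work is of two kinds.  Cilleruelo, Ruzsa, and Vinuesa
\cite{CRV10} and then Kravitz \cite{Kra21} identified the constants for
generalized Sidon sets and generalized difference bases with convolution
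constants.  There the number of representations tends to infinity,
whereas here it is one.  More recently, the counting bound was shown to
be asymptotically sharp for bases of any fixed order in finite cyclic
groups \cite{Cyc26}; see \cite{Dif26} for difference bases in finite
abelian groups.  A cyclic group has no large-scale profile to optimize,
and sums in it may wrap around.  The paper \cite{Cyc26} also reports a
construction by Davis for intervals in each fixed order.  That
construction is known to us only through the report, and no numerical
comparison with it is claimed.  None of these results is used below.

The remainder of the Introduction describes the proofs in the order in
which they appear.

\subsection*{Rounding via pencils of lines}

Rescaled bases converge to measures, which gives the upper bound in
Theorem~\ref{t:A} (\S\ref{s:constant}).  In the other direction, a random
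sample from a measure represents a typical target about $q$ times, for a
large prime~$q$ of our choosing.  The task is to spread those $q$
representations over $q$ different targets.  Two lines through the origin
of~$\FF_q^2$ span the plane unless they coincide, and the lines partition
the nonzero vectors.  Attach one plane to each target and give each of
its representations a line.  A representation is then confined to its own
line in its own plane, while it fills all other planes
(\S\ref{s:rounding}).  The outcome is an efficient basis in a group that
is far from cyclic.

\subsection*{Labels and carries}

Writing the coordinates of that group as digits of an integer introduces
carries.  Extra digits can absorb them, provided the summands are colored
and the colors in use can be read from the target
(\S\ref{s:integers}).  So the colors must be recorded in a cyclic group
first.  This is done in \S\ref{s:labels} by applying the pencil
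construction with the carries left in.  Carries confuse at most $h^2$
representations, however large $q$ is, so each application removes a
fixed fraction of the uncertainty about the colors.

\subsection*{The opposite regime}

After the analysis of $c_h$ in \S\ref{s:size}, a short independent
argument in \S\ref{s:fixed-k} refines Kirfel's theorem.  For fixed~$k$,
the digits of the competitive bases form a set definable in Presburger
arithmetic, with the following consequence (Theorem~\ref{t:fixed-k}).

\begin{theorem}\label{t:C}
For each $k$ there is a real algebraic number $d_k$ such that
$n(h,k) = d_k h^k + O(h^{k-1})$ as $h \to \infty$.
\end{theorem}

\subsection*{Broader context}

No closed form for $c_h$ or $c_\infty$ is obtained.  Theorem~\ref{t:B}
rules out the natural candidate, which comes from the density
$x^{1/h - 1}$.  The construction involves very large parameters, and it
would be useful to know the true rate of convergence in
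Theorem~\ref{t:A}.  Guy conjectured that for fixed $k$ and large~$h$,
finitely many polynomials in~$h$ give $n(h,k)$; see \cite{AB80}.  That
would force $d_k$ to be rational, and it is not decided here.

\begin{conv}\label{conv}
Throughout, $\NN = \{0,1,\dots\}$, $[n] = \{1,\dots,n\}$, and $\delta_x$
is the unit mass at~$x$.  The symbol $\EE$ denotes expectation or the
average over a finite set.  In \S\ref{s:constant}--\ref{s:integers},
fix $h \geq 2$ and a number $R > h$ of \emph{colors}.  Let $\cT$ be the
set of $h$-element subsets of~$[R]$.  Given measures
$\alpha_1,\dots,\alpha_R$ and $T \in \cT$, write $\alpha_T$ for the
convolution of the $\alpha_j$ with $j \in T$.  A positive integer is
\emph{rough} if all its prime factors exceed~$R$, and a finite cyclic
group is \emph{rough} if its order is.
\end{conv}

\section{The convolution constant}\label{s:constant}

This section compares the constant $c_h$ of Theorem~\ref{t:A} with its
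discrete counterparts.

\begin{prop}\label{p:upper}
$\limsup_{k \to \infty} h!\,n(h,k)/k^h \leq c_h$.
\end{prop}
\begin{proof}
Restrict $k$ to a sequence along which the ratio tends to its limit
superior~$c$.  Put $n = n(h,k)$, choose $A \subseteq \{0,\dots,n\}$ with
$|A| \leq k+1$ and $hA \supseteq \{0,\dots,n\}$, and let $\mu_k$ be
uniform on $\frac1n A$.  Along a further subsequence, $\mu_k$ converges
weakly to a probability measure $\mu$ on $[0,1]$.  Only $O(k^{h-1})$ sums
have a repeated summand, and every other sum occurs in at least $h!$
orders.  So for continuous $g \geq 0$,
$$
  \int g \, d\mu_k^{*h} \geq \frac{h!}{(k+1)^h}
  \Bigl(\sum_{x=0}^n g(x/n) - O(k^{h-1})\Bigr)
  \longrightarrow c\int_0^1 g.
$$
Therefore $\mu^{*h} \geq c\Leb$.
\end{proof}

\begin{lemma}\label{l:discrete}
Fix $0 < c < c_h$.  For every large integer $m$ there is a finitely
supported probability measure $\sigma$ on $\NN$ such that
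$\sigma^{*h}(x) \geq c/m$ for all integers $x$ with
$h\sqrt m \leq x \leq m$.
\end{lemma}
\begin{proof}
Choose $\mu$ with $\mu^{*h} \geq c'\Leb$ and $c' > c$.  Moving the mass
beyond~$1$ to the point~$1$ preserves this inequality, so assume $\mu$
lives on $[0,1]$.  Put $b = \lfloor\sqrt m\rfloor$.  Take independent
variables $X_i$ with law~$\mu$ and $U_i$ uniform on $\{0,\dots,b-1\}$,
and let $\sigma$ be the law of $\lfloor mX_1 \rfloor + U_1$.

Set $X = \sum_{i=1}^h X_i$ and $Z = \sum_{i=1}^h \lfloor mX_i \rfloor$,
so that $mX - h < Z \leq mX$.  For integers $b \leq y \leq m$,
$$
  \Pr(Z + U_1 = y) \geq \frac1b \Pr(y - b + h \leq mX \leq y)
  \geq \frac{c'(b-h)}{bm} \geq \frac cm.
$$
Now condition on $U_2,\dots,U_h$ and take $y = x - U_2 - \dots - U_h$.
\end{proof}

\section{Rounding}\label{s:rounding}

The goal here is to replace measures by unions of affine subspaces whose
sums barely overlap.  The result, Proposition~\ref{p:round}, is used in
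both \S\ref{s:labels} and~\S\ref{s:integers}.

\subsection{Pencils of lines}

\begin{lemma}\label{l:pencil}
Let $q \geq 3$ be prime and $S$ a finite set.  Suppose a finite family of
distinct $h$-element sets is partitioned into classes indexed by~$S$,
each class consisting of at most $q$ pairwise disjoint sets.  Assign to
each set~$f$ a line $\ell_f$ through the origin of~$\FF_q^2$, using
distinct lines within each class.  For large~$r$, let $W = \FF_q^{hr+1}$
and let $\pi_s\colon W \to \FF_q^2$, for $s \in S$, be projections onto
disjoint pairs of coordinates.  Then there are subspaces $P_v \subseteq W$
of dimension at most~$r$ such that
\begin{equation}\label{eq:span}
  \sum_{v \in f} P_v = \pi_s^{-1}(\ell_f), \qquad
  \text{where $s$ is the class of $f$,}
\end{equation}
for all but at most $2|S|$ of the sets~$f$.
\end{lemma}
\begin{proof}
Write $H_f$ for the hyperplane on the right of~\eqref{eq:span}, and put
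$W_v = \bigcap_{f \ni v} H_f$.  An element $v$ lies in at most one set of
each class.  Hence the annihilator $W_v^\perp$ is a direct sum, over
$s \in S$, of at most one line of functionals that factor
through~$\pi_s$.

For a set $f$ of the family, compute $\bigcap_{v \in f} W_v^\perp$ one
summand at a time.  The summand for $s$ is nonzero only if all $v \in f$
lie in sets of class~$s$ with the same line.  They then lie in one set of
class~$s$, which must be~$f$.  So the intersection is $H_f^\perp$, and
$\sum_{v \in f} W_v = H_f$.

Let $P_v$ be spanned by $r$ uniformly random vectors of~$W_v$, all chosen
independently.  If \eqref{eq:span} fails, then a nonzero functional
on~$H_f$ kills $P_v$ for every $v \in f$.  Up to scalars there are fewer
than $q^{hr}/(q-1)$ such functionals to consider.  One that is nonzero on
every $W_v$ with $v \in f$ kills the $P_v$ with probability $q^{-hr}$.
At most $hq^{|S|}$ others exist, and each is nonzero on some~$W_v$.  The
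failure probability is thus at most
$$
  \frac1{q-1} + hq^{|S|-r} \leq \frac2q.
$$
There are at most $q|S|$ sets, so the expected number of failures is at
most~$2|S|$.
\end{proof}

\subsection{From measures to subspaces}

\begin{defn}
A \emph{vertex} is an element of $[R] \times [n]$, and its \emph{color}
is its first coordinate.  An \emph{edge} is a set of $h$ vertices with
distinct colors, and its \emph{type} is the set $T \in \cT$ of those
colors.  If each vertex $v$ has a position $x_v$ in an abelian group,
the \emph{sum} of an edge $f$ is $\sum_{v \in f} x_v$.
\end{defn}

\begin{prop}\label{p:round}
Fix a rough cyclic group~$K$, finitely supported probability measures
$\alpha_1,\dots,\alpha_R$ on $\ZZ \times K$, a finite nonempty set
$S_0 \subseteq \ZZ \times K$, and $\beta,\eta > 0$.  Suppose that
functions $w_T\colon S_0 \to [0,1]$ satisfy
$$
  \sum_{T \in \cT} w_T \leq 1
  \quad\text{and}\quad
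  \alpha_T \geq \beta w_T \quad\text{on } S_0.
$$
Then there are a rough integer~$M$, a prime $q > \max(R,1/\eta)$, and
integers $n,r \geq 1$ with the following property.  Put
$\tK = \ZZ/M|K|\ZZ$ and $W = \FF_q^{hr+1}$.  Let
$S \subseteq \ZZ \times \tK$ be the preimage of~$S_0$, and view $w_T$ as
a function on~$S$.  There are coordinate projections
$\pi_s\colon W \to \FF_q^2$ for $s \in S$, positions
$x_v \in \ZZ \times \tK$, subspaces $P_v \subseteq W$, and a set of
\emph{selected} edges with sums in~$S$, such that:
\begin{enumerate}
\item
$n^h \leq qM/\beta$ and $\dim P_v \leq r$, and $x_v$ lies over the
support of~$\alpha_j$ if $v$ has color~$j$;
\item
a selected edge $f$ with sum $s$ has
$\sum_{v \in f} P_v = \pi_s^{-1}(\ell_f)$ for a line $\ell_f$, and
distinct selected edges with the same sum have distinct lines;
\item
the number $N_T(s)$ of selected edges of type $T$ and sum $s$ satisfies
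$$
  N_T(s) \leq qw_T(s)
  \quad\text{and}\quad
  \sum_{s \in S}\sum_{T \in \cT} \bigl(qw_T(s) - N_T(s)\bigr)
  \leq \eta q|S|.
$$
\end{enumerate}
\end{prop}
\begin{proof}
Fix a large prime~$q$, put $n = \lfloor (qM/\beta)^{1/h} \rfloor$, and
let $M \to \infty$ through rough integers.  Lift each $\alpha_j$ to
$\ZZ \times \tK$ by spreading it uniformly over fibers.  Choose the
positions independently, those of color $j$ from the lift of~$\alpha_j$.
Let $X_T(s)$ count the edges of type $T$ and sum~$s$.  If $s \in S$ lies
over~$s_0$, then $\EE X_T(s) = n^h\alpha_T(s_0)/M$, so
$$
  qw_T(s) - o(1) \leq \EE X_T(s) \leq q/\beta.
$$

Each of two distinct edges has a vertex outside the other, and the lifted
measures have atoms of mass at most $1/M$.  So both edges have sum~$s$
with probability at most~$M^{-2}$.  There are $O(n^{2h-1})$ pairs of
distinct intersecting edges.  The expected number of such pairs with both
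sums equal to $s$ is therefore $O(1/n) = o(1)$, uniformly in~$s$.  Sums
of disjoint edges are independent, so the variance of $X_T(s)$ is at most
$q/\beta + o(1)$.

Discard every edge that meets another edge with the same sum.  From the
remaining edges of type $T$ and sum $s \in S$, keep
$\lfloor qw_T(s) \rfloor$, or all of them if there are fewer.  The
expected shortfall from $qw_T(s)$ is at most $1 + \sqrt{q/\beta} + o(1)$.
Fix a large $M$ and positions for which the total shortfall is at most
$|S||\cT|(2 + \sqrt{q/\beta})$.

Apply Lemma~\ref{l:pencil} to the kept edges, classified by their sums,
and select those that satisfy~\eqref{eq:span}.  This adds at most $2|S|$
to the shortfall, which is then below $\eta q|S|$ because $q$ is large.
\end{proof}

\begin{defn}\label{d:u}
In Proposition~\ref{p:round}, define $u_T\colon S \times W \to \{0,1\}$
by setting $u_T(s,y) = 1$ if $\pi_s(y) \in \ell_f \smallsetminus \{0\}$
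for some selected edge $f$ of type $T$ and sum~$s$.
\end{defn}

Distinct lines meet only at the origin, and
$\EE_y u_T(s,y) = N_T(s)(q-1)/q^2$.  Hence
\begin{equation}\label{eq:u}
  \sum_T u_T \leq 1
  \quad\text{and}\quad
  \EE_{S \times W} \sum_T u_T \geq \EE_{S_0} \sum_T w_T - 2\eta.
\end{equation}

\begin{remark}
Sampling from a measure to obtain many representations of each target is
the method of \cite{CRV10,Kra21}.  The pencil adds noise that hides a
coordinate from all but the intended summands.  That idea is familiar in
cryptography, from conditional disclosure of secrets \cite{GIKM00} and
additive randomized encodings \cite{HIKR23}.  The extra feature needed
here is that the disclosed regions nearly partition the group.
\end{remark}

\section{Labels on cyclic groups}\label{s:labels}

This section constructs one measure for each color, on a cyclic group,
such that the convolutions $\nu_T$ are nearly uniform on the blocks of a
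partition.

\subsection{Weightings}

\begin{defn}
A \emph{weighting} consists of a rough cyclic group~$K$, probability
measures $\nu_1,\dots,\nu_R$ on~$K$, and functions
$w_T\colon K \to [0,1]$ for $T \in \cT$, such that
$$
  \sum_T w_T \leq 1
  \quad\text{and}\quad
  \nu_T \geq \frac{|\cT|}{|K|}\,w_T.
$$
Its \emph{mass} and \emph{impurity} are
$$
  \mass(w) = \EE_K \sum_T w_T
  \quad\text{and}\quad
  \imp(w) = \EE_K \sum_{T \neq T'} w_T w_{T'},
$$
the second sum being over ordered pairs.
\end{defn}

\begin{example}\label{e:trivial}
The trivial group with $w_T = 1/|\cT|$ is a weighting of mass~$1$ and
impurity less than~$1$.
\end{example}

\begin{lemma}\label{l:contract}
For every weighting $w$ and every $\eta > 0$, there is a weighting $w'$
with
$$
  \mass(w') \geq \mass(w) - 3\eta
  \quad\text{and}\quad
  \imp(w') \leq (1 - h^{-2})\imp(w).
$$
\end{lemma}
\begin{proof}
Apply Proposition~\ref{p:round} with $\alpha_j = \delta_0 \times \nu_j$,
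$S_0 = \{0\} \times K$, and $\beta = |\cT|/|K|$.  Identify $S$ with
$\tK$, and write $W = \FF_q^d$.  Let $\xi_j$ be the average, over the $n$
vertices $v$ of color~$j$, of the uniform probability measures on
$\{x_v\} \times P_v$.  A selected edge of type $T$ and sum $s$
contributes to $\xi_T$ a mass $n^{-h}$, spread uniformly over
$\{s\} \times \pi_s^{-1}(\ell_f)$.  Thus
\begin{equation}\label{eq:xi}
  \xi_T(s,y) \geq \frac{q}{n^h|W|}\,u_T(s,y)
  \geq \frac{|\cT|}{|\tK||W|}\,u_T(s,y).
\end{equation}

\emph{The new measures.}  Take a large rough integer $B$, and let $K'$ be
cyclic of order $|\tK|(Bq)^d$.  Write its elements in mixed radix, with
digits
$$
  s, t_1, y_1, \dots, t_d, y_d
  \quad\text{and radices}\quad
  |\tK|, B, q, \dots, B, q,
$$
least significant first.  Define $\nu'_j$ by drawing $(s,y)$ from $\xi_j$
and drawing the $t_i$ uniformly and independently.

Let $p$ be the law of a sum of $h$ independent uniform elements of
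$\{0,\dots,B-1\}$, and put $p^-(x) = \min_{0 \leq c < h} p(x-c)$.  For
$\kappa \in \{0,\dots,h-1\}^d$, set
$$
  \omega(t,\kappa) = \prod_{i=1}^d Bp^-(t_i + B\kappa_i).
$$
The law $p$ is uniform modulo~$B$.  Also
$\sum_x |p(x+1) - p(x)| \leq 2/B$, so $\sum_x p^-(x) \geq 1 - 2h/B$.
Consequently, for large~$B$,
\begin{equation}\label{eq:omega}
  \sum_\kappa \omega(t,\kappa) \leq 1
  \quad\text{and}\quad
  \EE_t \sum_\kappa \omega(t,\kappa) \geq (1 - 2h/B)^d \geq 1 - \eta.
\end{equation}

\emph{The new weights.}  Add independent samples from the $\nu'_j$ with
$j \in T$.  All carries lie in $\{0,\dots,h-1\}$.  Consider the event
that the sum has digits $(s,t,y)$ and that the carry out of position
$t_i$ is $\kappa_i$ for every~$i$.  It occurs exactly when
\begin{itemize}
\item
the $(s,y)$-parts of the samples add to $(s, y - \kappa)$ in
$\tK \times W$, and
\item
for each $i$, their $t_i$-digits add to the integer
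$t_i + B\kappa_i - c_i$.
\end{itemize}
Here $c_i$, the carry into position $t_i$, is a function of $\kappa$ and
the $(s,y)$-parts alone.  Conditioning on those parts and summing
over~$\kappa$ gives
$$
  \nu'_T(s,t,y) \geq B^{-d} \sum_\kappa \omega(t,\kappa)\,\xi_T(s,y-\kappa).
$$
By \eqref{eq:u}, \eqref{eq:xi}, and~\eqref{eq:omega}, the functions
$$
  w'_T(s,t,y) = \sum_\kappa \omega(t,\kappa)\,u_T(s,y-\kappa)
$$
form a weighting on $K'$ of mass at least $\mass(w) - 3\eta$.

\emph{The impurity.}  Fix $s$ and~$t$, and consider
$$
  I(\kappa,\kappa') =
  \EE_y \sum_{T \neq T'} u_T(s,y-\kappa)\,u_{T'}(s,y-\kappa').
$$
If $\pi_s(\kappa) = \pi_s(\kappa')$ then $I(\kappa,\kappa') = 0$, because
$u_T(s,y)$ depends only on $s$ and $\pi_s(y)$ and is nonzero for at most
one~$T$.  In all cases, translates of two distinct lines meet in exactly
one point, so
$$
  I(\kappa,\kappa') \leq \sum_{T \neq T'} \frac{N_T(s)N_{T'}(s)}{q^2}
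  \leq \sum_{T \neq T'} w_T(s)w_{T'}(s).
$$
Since $\pi_s$ is a projection onto two coordinates, $\pi_s(\kappa)$ takes
at most $h^2$ values.  By Cauchy--Schwarz and~\eqref{eq:omega}, the sum
of $\omega(t,\kappa)\omega(t,\kappa')$ over the pairs with
$\pi_s(\kappa) \neq \pi_s(\kappa')$ is at most $1 - h^{-2}$.  Averaging
over $s$ and $t$ gives the claim.
\end{proof}

\subsection{Reading the colors}

\begin{prop}\label{p:labels}
For $0 < \delta < 1$ there are a rough cyclic group~$K$, probability
measures $\nu_1,\dots,\nu_R$ on~$K$, and a \emph{label}
$\lambda\colon K \to \cT$, such that
$$
  \nu_{\lambda(z)}(z) \geq (1-\delta)\,|\cT|/|K|
$$
for all but at most $\delta|K|$ elements $z \in K$.
\end{prop}
\begin{proof}
Put $\eps = \delta^2/3$ and choose $i$ with $(1 - h^{-2})^i \leq \eps$.
Starting from Example~\ref{e:trivial}, apply Lemma~\ref{l:contract} $i$
times with $\eta = \eps/(3i)$.  The result has mass at least $1 - \eps$
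and impurity at most~$\eps$.  Let $\lambda(z)$ be a type $T$ that
maximizes $w_T(z)$.  Then
$$
  \EE_z w_{\lambda(z)}(z) \geq \EE \sum_T w_T^2
  \geq \mass(w)^2 - \imp(w) \geq 1 - \delta^2.
$$
Markov's inequality, applied to $1 - w_{\lambda(z)}(z)$, finishes the
proof.
\end{proof}

\begin{remark}
Proposition~\ref{p:labels} is a fractional relative of the cyclic theorem
in \cite{Cyc26}: a nearly perfect basis of a cyclic group yields a label
when each of its elements is given a separate color.  The contraction in
Lemma~\ref{l:contract} is analogous to the loss of heterozygosity in the
Wright--Fisher model of genetic drift, with population size~$h^2$.
\end{remark}

\section{Passage to the integers}\label{s:integers}

Once the type of a representation can be read from the target, carries
can be cancelled at negligible cost.  Write $k_h(N)$ for the least size
of a set $A \subseteq \NN$ with $\{0,\dots,N\} \subseteq hA$.  Put
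$$
  \Delta = \prod_{1 \leq i < j \leq R}(j-i)
  \quad\text{and}\quad
  D = \Delta^h.
$$
Both are coprime to every rough integer.

\subsection{Buffers}

\begin{lemma}\label{l:buffer}
There is an integer $C = C(h,R)$ with the following property.  For every
large $L \equiv 1 \pmod \Delta$ there are sets
$B_1,\dots,B_R \subseteq \{0,\dots,CL^h\}$, each of size at most $L + C$,
and for each $T \in \cT$ a complete residue system $B_T^*$ modulo~$L^h$,
such that
$$
  b - cD \in \sum_{j \in T} B_j
  \quad\text{for all } b \in B_T^* \text{ and } c \in \{0,\dots,h-1\}.
$$
\end{lemma}
\begin{proof}
Define $\psi\colon \ZZ^h \to \ZZ$ by $\psi(e_i) = L^{i-1}\Delta^{h-i}$,
and let $J$ be the shift with $Je_i = e_{i+1}$ and $Je_h = 0$.  Then
$\psi \circ (L - \Delta J)$ sends $e_h$ to $L^h$ and the other $e_i$
to~$0$.  Put $v_j = (1,j,\dots,j^{h-1})$.

Fix $T$, and let $V$ be the matrix with columns $v_j$ for $j \in T$.  Its
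Vandermonde determinant divides~$\Delta$.  So $E = \Delta V^{-1}JV$ and
$a_0 = \Delta V^{-1}e_1$ have integer entries, and they do not depend
on~$L$.  Since $\psi(Va_0) = D$ is coprime to~$L$, the map $\psi V$ is
onto $\ZZ/L^h\ZZ$.  It vanishes modulo $L^h$ on $(L - E)\ZZ^h$, because
$V(L - E) = (L - \Delta J)V$.

For large $L$ the matrix $L - E$ is nonsingular.  Thus for any integer
$C_0$, each residue modulo $L^h$ contains a number $\psi(Va)$ with $a$ an
integer point of
$$
  (C_0,\dots,C_0) + (L - E)[0,1)^h.
$$
Choose one such number for each residue to form $B_T^*$.  If
$C_0 = C_0(h,R)$ is large enough, then $a - ca_0 \in [0, L + 2C_0]^h$ for
all these $a$, all $T$, and $0 \leq c < h$.  Since
$\psi(Va) - cD = \psi(V(a - ca_0))$, the sets
$B_j = \{i\psi(v_j) \mid 0 \leq i \leq L + 2C_0\}$ have the required
sums.  Finally, $0 < \psi(v_j) \leq hR^{h-1}L^{h-1}$ when $L \geq \Delta$.
\end{proof}

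\begin{remark}
The $B_j$ are line segments in general position.  Three such segments
underlie the constructions for $h = 2$ in \cite{Mro79,Koh17}, and related
configurations in cyclic groups appear in \cite{BEL17}.
\end{remark}

\subsection{Exceptional targets}

\begin{lemma}\label{l:mop}
Let $X \subseteq \NN$ be a union of at most $u$ arithmetic progressions
with the same positive difference and at most $\Lambda$ terms each.  If
$\Lambda \geq u^{h-1} \geq 1$, then $X \subseteq hF$ for a set
$F \subseteq \NN$ with $|F| \leq 2h(u\Lambda)^{1/h}$.
\end{lemma}
\begin{proof}
Let $X_0$ be the set of first terms and $g$ the difference.  Put
$z = (u\Lambda)^{1/h} \geq u$, $a = \lceil z/u \rceil$, and
$b = \lceil z \rceil$, so that $ab^{h-1} \geq \Lambda$.  Take $F$ to be
the union of $X_0 + g\{0,\dots,a-1\}$ and the sets
$gab^i\{0,\dots,b-1\}$ for $0 \leq i \leq h-2$.  Each of these $h$ sets
has at most $2z$ elements, and their sum contains~$X$.
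\end{proof}

\subsection{Transfer}

\begin{prop}\label{p:transfer}
Let $G = \ZZ/m_0\ZZ \times \dots \times \ZZ/m_d\ZZ$ with every $m_i$
rough, and let $\lambda\colon \ZZ/m_0\ZZ \to \cT$ be any map.  Let
$A_1,\dots,A_R \subseteq \NN \times G$ have at most $a$ elements each.
Suppose that $(x,y) \in \sum_{j \in \lambda(y_0)} A_j$ for all but at
most $\eps m|G|$ elements $(x,y)$ of $\{0,\dots,m\} \times G$, where
$m \geq 1$.  Then
$$
  \limsup_{N \to \infty} \frac{k_h(N)}{N^{1/h}}
  \leq \frac{Ra}{(m|G|)^{1/h}} + C'\Bigl(\eps + \frac1m\Bigr)^{1/h},
$$
where $C'$ depends only on $h$ and~$R$.
\end{prop}
\begin{proof}
Choose large $L_0,\dots,L_d \equiv 1 \pmod \Delta$ with $L_i^h \geq 2D$.
Let $B_{i,j}$ and $B_{i,T}^*$ be the sets of Lemma~\ref{l:buffer} for
$L = L_i$.  Put $Q_i = \prod_{l<i} m_lL_l^h$ and $Q = Q_{d+1}$.  For
$x \in \ZZ$ and $y,b \in \ZZ^{d+1}$, define the linear form
$$
  \Phi(x,y,b) = Qx + \sum_{i=0}^d Q_iD^{d-i}(Dy_i + m_ib_i).
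$$
Its value is unchanged when $m_i$ is added to $y_i$ and $D$ is subtracted
from~$b_i$.  Represent elements of $G$ by vectors with
$0 \leq y_i < m_i$, and set
$$
  A = \bigcup_{j=1}^R \bigl\{\Phi(x,y,b) \bigm| (x,y) \in A_j
      \text{ and } b_i \in B_{i,j} \text{ for all } i\bigr\}
  \subseteq \NN.
$$

\emph{Decoding.}  Every integer $z$ equals $\Phi(x,y,b)$ for some
$x \in \ZZ$, $y \in G$, and $b_i \in B_{i,T}^*$, where
$T = \lambda(y_0)$.  Indeed, $D$ is a unit modulo each $m_i$ and each
$L_i^h$.  So one can solve in turn for $y_0, b_0, y_1, b_1, \dots$,
finding $y_i$ from the congruence modulo $Q_im_i$ and $b_i$ from the
congruence modulo $Q_{i+1}$.  The type $T$ is known before any $b_i$ is
chosen.

Since $0 \leq b_i \leq hCL_i^h$, the $i$th term of the sum defining
$\Phi$ is nonnegative and at most
$(hC+1)Q_{i+1}D^{d-i} \leq (hC+1)2^{i-d}Q$.  So if $0 \leq z \leq mQ$,
then $-C_1 \leq x \leq m$, where $C_1 = 2(hC+1)$.

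\emph{Representation.}  Suppose the decoded pair is
$(x,y) = \sum_{j \in T}(x^j,y^j)$ with $(x^j,y^j) \in A_j$.  As integers,
$\sum_j y_i^j = y_i + c_im_i$ with $0 \leq c_i < h$.  By
Lemma~\ref{l:buffer} there are $b_i^j \in B_{i,j}$ with
$\sum_j b_i^j = b_i - c_iD$.  Then
$z = \sum_j \Phi(x^j,y^j,b^j) \in hA$.

\emph{Exceptions.}  At most $(\eps m + C_1)|G|$ pairs $(x,y)$ with
$-C_1 \leq x \leq m$ have no such representation.  Fix one of them and
fix $b_0,\dots,b_{d-1}$.  As $b_d$ varies, $\Phi$ stays in a progression
with difference $Q_dm_d$ and $\Lambda = hCL_d^h + 1$ terms.  Hence
$\{0,\dots,mQ\} \smallsetminus hA$ is covered by the nonnegative parts of
$$
  u = \bigl\lfloor(\eps m + C_1)|G|\bigr\rfloor \prod_{i<d} L_i^h
$$
such progressions, and $u\Lambda \leq 2hC(\eps + C_1/m)\,mQ$.  For large
$L_d$, Lemma~\ref{l:mop} applies and gives
$$
  \frac{k_h(mQ)}{(mQ)^{1/h}}
  \leq \frac{Ra}{(m|G|)^{1/h}} \prod_{i=0}^d \Bigl(1 + \frac C{L_i}\Bigr)
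  + C'\Bigl(\eps + \frac1m\Bigr)^{1/h}.
$$
Let $L_d \to \infty$ through $1 + \Delta\NN$.  Consecutive values of $mQ$
have ratio tending to~$1$ and $k_h$ is nondecreasing, so the limiting
bound applies to the limit superior over all~$N$.  Then let the other
$L_i$ tend to infinity.
\end{proof}

\begin{thm}\label{t:main}
For every $h \geq 2$, one has $n(h,k) \sim c_hk^h/h!$ as $k \to \infty$.
\end{thm}
\begin{proof}
The upper bound is Proposition~\ref{p:upper}, which with
Example~\ref{e:known} also shows $c_h > 0$.  For the lower bound, fix
$0 < c < c_h$, $0 < \delta < 1$, and a large~$m$.  Take $\sigma$ from
Lemma~\ref{l:discrete} and $K$, $\nu_j$, $\lambda$ from
Proposition~\ref{p:labels}.  Let $S_0$ consist of the pairs
$(x,z) \in \ZZ \times K$ such that $h\sqrt m \leq x \leq m$ and $z$
satisfies the inequality of Proposition~\ref{p:labels}.  Let $w_T(x,z)$
be $1$ if $T = \lambda(z)$ and $0$ otherwise.
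Proposition~\ref{p:round} applies with
$$
  \alpha_j = \sigma \times \nu_j, \qquad
  \beta = \frac{(1-\delta)c|\cT|}{m|K|}, \qquad \eta = \delta.
$$

Put $G = \tK \times W$ and pull $\lambda$ back to~$\tK$.  Let
$A_j \subseteq \NN \times G$ be the union of the sets
$\{x_v\} \times P_v$ over the vertices of color~$j$.  Then
$|A_j| \leq a = nq^r$, and
$$
  a^h \leq \frac{M|W|}{\beta} = \frac{m|G|}{(1-\delta)c|\cT|}.
$$
Every selected edge with sum $(x,z)$ has type $\lambda(z)$.  By
\eqref{eq:u}, all but a fraction $2\delta$ of the points $(x,z,y)$ of
$S \times W$ therefore lie in $\sum_{j \in \lambda(z)} A_j$.  So
Proposition~\ref{p:transfer} applies with
$\eps = 3\delta + (h\sqrt m + 1)/m$.  Letting $\delta \to 0$ and
$m \to \infty$ with $R$ fixed gives
$$
  \limsup_{N \to \infty} \frac{k_h(N)^h}{N}
  \leq \frac{R^h}{c\binom Rh}.
$$
The left side does not involve $R$ or~$c$.  Letting $R \to \infty$ and
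$c \to c_h$ bounds it by $h!/c_h$.  Since $k_h(N) \leq k+1$ implies
$n(h,k) \geq N$, the theorem follows.
\end{proof}

\section{Size of the constants}\label{s:size}

By normalizing and rescaling, a positive measure $\mu$ on $[0,\infty)$
whose $h$th convolution power dominates Lebesgue measure on $[0,X]$ shows
that
\begin{equation}\label{eq:scale}
  c_h \geq X/\mu[0,\infty)^h.
\end{equation}
In this section, measures are identified with their densities when they
have them.

\subsection{The power law is never optimal}

\begin{example}\label{e:gamma}
Put $\theta = 1/h$.  The density $f(x) = x^{\theta-1}/\Gamma(\theta)$ on
$(0,\infty)$ has Laplace transform $s^{-\theta}$, so $f^{*h} = 1$.  Its
mass on $[0,X]$ is $X^\theta/\Gamma(1+\theta)$.  Therefore
$c_h \geq \Gamma(1+\theta)^h$.
\end{example}

The power law covers no point of the interval more than necessary.  It
can still be improved, by gathering a little mass near the midpoint and
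using the sums of two gathered points to extend the range.

\begin{thm}\label{t:strict}
$c_h > \Gamma(1+1/h)^h$ for every $h \geq 2$.
\end{thm}
\begin{proof}
Keep the notation of Example~\ref{e:gamma} and put $\alpha = 1 - \theta$.
For $w > 0$, let $\psi_w$ be the stable law on $(0,\infty)$ with Laplace
transform $\exp(-(ws)^\alpha)$ \cite[\S XIII.6]{Fel71}.  Three properties
are needed.
\begin{itemize}
\item
Its density is at most $C_0/w$ for a constant $C_0$, since the
characteristic function of $\psi_1$ is integrable.
\item
$(1 - e^{-1})\,\psi_w(X,\infty) \leq 1 - \exp(-(w/X)^\alpha)
\leq (w/X)^\alpha$ for $X > 0$.
\item
$f^{*(h-1)} * (\delta_0 - \psi_w)
= \int_0^{w^\alpha} \psi_{r^{1/\alpha}}\,dr \geq 0$, by comparing Laplace
transforms.
\end{itemize}

Fix a small $\eps > 0$ depending on $h$, and let $a \to 0^+$.  Put
$w = C_0a/f(2)$ and $t = (\eps a^2)^{1/(1+\theta)}$.  Because
$1 < 2/(1+\theta) < 2 - \theta$,
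\begin{equation}\label{eq:orders}
  t = o(w) \quad\text{and}\quad a^{2-\theta} = o(t).
\end{equation}
Let $u$ be the uniform probability density on $[0,t]$, and set
$$
  \varphi = a\,\delta_{1/2} * u * (\delta_0 - \psi_w)
  \quad\text{and}\quad
  \nu = f + \varphi.
$$
The choice of $w$ makes $\nu \geq 0$ on $[0,2]$.  Also $\nu = f$ on
$[0,\frac12)$ and $\nu \leq f$ on $(1,\infty)$.

Expand $\nu^{*h}$ by the binomial theorem.  The term linear in $\varphi$
is nonnegative, and terms of degree at least $3$ in $\varphi$ vanish
below~$\frac32$.  The quadratic term is
$$
  \binom h2 a^2\,\delta_1 * g * (\delta_0 - \psi_w)^{*2},
  \quad\text{where } g = f^{*(h-2)} * u * u.
$$
On $[0,t]$ one has $g(y) = t^{-2}y^{2-2\theta}/\Gamma(3-2\theta)$, which
is increasing.  So on that interval
$g * (\delta_0 - \psi_w)^{*2} \geq (1 - 2\psi_w[0,t])\,g \geq g/2$, by
\eqref{eq:orders}.  Therefore $\nu^{*h} \geq 1$ on $[0,1+t]$, and
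$$
  \nu^{*h} \geq 1 + C_1a^2t^{-2\theta} = 1 + C_1t^{1-\theta}/\eps
  \quad\text{on } [1 + \tfrac t2, 1+t],
$$
with $C_1 > 0$ depending only on~$h$.

Let $\mu$ be the restriction of $\nu$ to $[0, 1 + \frac t2]$.  Then
$\mu^{*h} = \nu^{*h}$ on that interval.  On $[1 + \frac t2, 1+t]$, a sum
that is lost by the restriction has one summand above~$1$, and the others
total at most~$t$.  So there
$$
  \nu^{*h} - \mu^{*h} \leq hf(1)\int_0^t f^{*(h-1)} = C_2t^{1-\theta},
$$
with $C_2$ depending only on~$h$.  If $\eps < C_1/C_2$, then
$\mu^{*h} \geq 1$ on all of $[0,1+t]$.

Finally, $\varphi[0, 1 + \frac t2] \leq a\psi_w(\frac14,\infty) =
O(a^{2-\theta}) = o(t)$.  By~\eqref{eq:scale},
$$
  c_h \geq \Gamma(1+\theta)^h\,\frac{1+t}{1 + t/2 + o(t)},
$$
and the last factor exceeds $1$ for small~$a$.
\end{proof}

\begin{remark}
St\"ohr \cite{Sto55} showed that the counting function $A(x)$ of a basis
of order $h$ for~$\NN$ satisfies
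$\limsup A(x)^h/x \geq h!/\Gamma(1+1/h)^h$.  By Theorems~\ref{t:main}
and~\ref{t:strict}, no such basis has $A(N) \sim k_h(N)$.
\end{remark}

\subsection{Large orders}

Recall that a law is \emph{infinitely divisible} if it is an $r$th
convolution power for every $r \geq 1$, and recall $c_\infty$ from
Theorem~\ref{t:B}.

\begin{thm}\label{t:large}
$\lim_{h \to \infty} c_h = \inf_h c_h = c_\infty
\geq \frac{11}{10}e^{-\gamma}$.
\end{thm}
\begin{proof}
Convolution roots of a law on $[0,\infty)$ live on $[0,\infty)$, so
$c_h \geq c_\infty$ for all~$h$.  Conversely, let $0 < c < \limsup c_h$,
and choose $\mu_h$ with $\mu_h^{*h} \geq c\Leb$ for infinitely many~$h$.
Along a subsequence, $\mu_h^{*h}$ converges vaguely on $[0,\infty)$ to a
measure $\tau \geq c\Leb$ of mass at most~$1$.  The Laplace transforms
converge at every $s > 0$.  For fixed~$r$, the Laplace transform of
$\mu_h^{*\lfloor h/r \rfloor}$ then tends to the $r$th root of that
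of~$\tau$.  So any vague limit point of these measures is an $r$th
convolution root of~$\tau$.  Thus $\tau$ divided by its mass is
infinitely divisible and dominates $c\Leb$, whence $c \leq c_\infty$.

For the numerical bound, let $\rho$ be Dickman's function: it is $0$ for
$x < 0$, it is $1$ on $[0,1]$, and it continues by
$x\rho'(x) = -\rho(x-1)$.  The density $e^{-\gamma}\rho$ has Laplace
transform $\exp\int_0^1 (e^{-sx} - 1)\,dx/x$ \cite[Ch.~III.5]{Ten15}, so
it is infinitely divisible \cite[\S XIII.7]{Fel71}.  Convolve it with the
Poisson law of mean $a = \log 2$.  The result is infinitely divisible,
with density $\frac12e^{-\gamma}F$, where
$F(x) = \sum_{i \geq 0} a^i\rho(x-i)/i!$.

Since $\rho \leq 1$, one has $\rho(x) \geq 1 - \log x$ for $x \geq 1$.
Hence $F \geq 1$ on $[0,1]$ and $F \geq 1 - \log x + a \geq 1$ on
$[1,2]$.  On $[2,2.2]$,
$$
  F(x) \geq 1 - \log\frac x2 - a\log(x-1) + \frac{a^2}2
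  \geq 1 - 0.096 - 0.127 + 0.240 > 1.
$$
Rescaling $[0,2.2]$ to $[0,1]$ gives $c_\infty \geq 1.1\,e^{-\gamma}$.
\end{proof}

\section{A fixed number of denominations}\label{s:fixed-k}

In this section $k$ is fixed, $h$ varies, and implied constants depend
only on~$k$.  A subset of $\NN^d$ is \emph{Presburger definable} if it is
described by a first-order formula built from linear inequalities with
integer coefficients.  By a theorem of Ginsburg and Spanier \cite{GS66},
every such set is a finite union of translates of finitely generated
submonoids of~$\NN^d$.

\begin{defn}
Fix a positive integer~$C$.  Consider an integer $h \geq 1$ and a lower
triangular $k \times k$ integer matrix $m = (m_{ij})$ such that
\begin{equation}\label{eq:box}
  0 \leq m_{ij} \leq h+1, \qquad m_{ii} \geq 2, \qquad Cm_{ii} \geq h.
\end{equation}
Put $a_1 = 1$ and $a_{i+1} = \sum_{j \leq i} m_{ij}a_j$ for
$1 \leq i \leq k$.  Let $\Omega_C$ be the set of such pairs $(h,m)$ for
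which every integer in $[0,a_{k+1})$ is a sum of at most $h$ terms from
$a_1,\dots,a_k$.
\end{defn}

\begin{lemma}\label{l:definable}
The set $\Omega_C$ is Presburger definable.
\end{lemma}
\begin{proof}
Write $x \cdot a = \sum_{i \leq k} x_ia_i$, and let $m_i$ be row $i$
of~$m$.  The vectors $r_i = e_{i+1} - m_i$ for $i < k$ satisfy
$r_i \cdot a = 0$, and with $e_1$ they form a basis of~$\ZZ^k$.  So they
are a basis of the lattice $x \cdot a = 0$.  If $x = \sum_l s_lr_l$, then
$$
  s_ia_{i+1} = -\sum_{j \leq i} x_ja_j
  - \sum_{l > i} s_l \sum_{j \leq i} m_{lj}a_j.
$$
Assume \eqref{eq:box} and that all entries of $x$ are $O(h)$.  The $a_j$
increase and $a_{i+1} \geq ha_i/C$, so downward induction on $i$ bounds
every $s_i$ in terms of $k$ and~$C$.  For such~$x$, the condition
$x \cdot a = 0$ is therefore a finite disjunction of linear systems
in~$(x,m)$.

Let $X = \{0,\dots,k(h+1)\}^k$.  By greedy expansion, every integer in
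$[0,a_{k+1})$ is $x \cdot a$ for some $x \in X$.  So, given
\eqref{eq:box}, membership in $\Omega_C$ says the following: for all
$x,y \in X$ with $(x + y + e_1 - m_k) \cdot a = 0$, there is
$z \in \NN^k$ with $\sum z_i \leq h$ and $(x - z) \cdot a = 0$.  This is
a Presburger formula by the first paragraph.
\end{proof}

\begin{thm}\label{t:fixed-k}
There is a real algebraic number $d_k$ such that
$n(h,k) = d_kh^k + O(h^{k-1})$.
\end{thm}
\begin{proof}
Take an extremal basis $1 = a_1 < \dots < a_k$ and put
$a_{k+1} = n(h,k) + 1$.  Then $a_{k+1} > a_k$, because
$n(h,k) > n(h,k-1)$.  Since $a_{i+1} - 1$ is representable,
$a_{i+1} \leq ha_i + 1$.  So the greedy expansion of $a_{i+1}$ in
$a_1,\dots,a_i$ has digits $m_{ij} \leq h+1$.  Comparison with the powers
of $\lfloor h/k \rfloor + 1$ gives
$(h/k)^k \leq a_{k+1} \leq \prod_i (m_{ii} + 1)$.  Thus \eqref{eq:box}
holds for large~$h$, with some $C = C(k)$.

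Consequently $n(h,k) + 1$ is the maximum of $a_{k+1}$ over the $m$ with
$(h,m) \in \Omega_C$.  Expanding the recursion shows that
$a_{k+1} = \prod_i m_{ii} + O(h^{k-1})$.

By Lemma~\ref{l:definable}, the projection of $\Omega_C$ to the
coordinates $(h,m_{11},\dots,m_{kk})$ is a finite union of sets
$b + \NN g_1 + \dots + \NN g_l$.  Ignore those that are single points,
and take all $g_i$ nonzero.  Each $g_i$ has positive first coordinate, by
\eqref{eq:box}.  So the cone on the $g_i$ meets the hyperplane $h = 1$ in
a rational polytope $\{1\} \times P$.  Let $d_k$ be the maximum of
$p_1 \cdots p_k$ over the union of these finitely many polytopes~$P$.  It
is algebraic by the Tarski--Seidenberg theorem.

For large~$h$, any $(h,m) \in \Omega_C$ has diagonal $hp + O(1)$ with $p$
in one of the polytopes.  This proves the upper bound.  For the lower
bound, take a maximizing point~$p$ and its set
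$b + \NN g_1 + \dots + \NN g_l$.  Write $(h - b_0)(1,p)$ as a nonnegative
real combination of the $g_i$, where $b_0$ is the first coordinate
of~$b$.  Round the coefficients down and add~$b$.  This yields
$(h',m) \in \Omega_C$ with $h' \leq h$ and diagonal $hp + O(1)$.  Hence
$n(h,k) \geq n(h',k) \geq d_kh^k - O(h^{k-1})$.
\end{proof}

\begin{remark}
Greedy expansions and the exchanges $r_i$ are the standard tools for this
regime \cite{Hof68,Kir90}, and the existence of $d_k$ is Kirfel's
theorem.  Dougherty and Faber \cite{DF04} obtained an analogous error
term for abelian Cayley graphs of fixed degree.  They also reduced that
problem to maximizing polynomials over finitely many polytopes.
\end{remark}

\end{document}
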